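\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\def\PP{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\ve{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\pd{\partial}
\def\sse{\subseteq}
\def\sm{\setminus}

\begin{document}

\begin{center}
\LARGE\textbf{A Shape Theorem for Dielectric Breakdown in the Stable Phase}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove a shape theorem for a lattice model of Laplacian growth.
In the dielectric breakdown model, a cluster in $\Z^d$ grows across a boundary edge chosen with probability proportional to the power $\eta$ of its harmonic measure.
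We treat the range $-1<\eta<0$, which is the lattice counterpart of Hastings--Levitov aggregation with $0<\alpha<1$.
Harmonic measure is not smoothed in any way.
In every dimension $d\ge2$, the rescaled cluster converges almost surely to a deterministic convex body, which it fills.
This body has a continuously differentiable boundary and is characterized by an inequality for its exterior potential.
The proof rests on a martingale attached to a fixed point outside the cluster.
\end{abstract}

\section{Introduction}
Let $A$ be a finite non-empty subset of $\Z^d$, where $d\ge2$.
Its \emph{potential} $G_A$ is the unique function on $\Z^d$ which vanishes on $A$, is discrete harmonic off $A$, and satisfies, as $|x|\to\infty$,
\begin{equation}\label{NORM}
G_A(x)=\log|x|+O(1)\quad\text{if }d=2,\qquad G_A(x)\to1\quad\text{if }d\ge3.
\end{equation}
See \cite[Chapter 6]{LL}.
The harmonic measure from infinity of an edge joining $A$ to a site $x\notin A$ is proportional to $G_A(x)$.
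The zero set of $G_A$ consists of $A$ and its \emph{holes}, that is, the finite components of its complement.

Niemeyer, Pietronero and Wiesmann \cite{NPW} introduced the following growth rule, with parameter $\eta$.
Start from $\cA_1=\{0\}$.
Given $\cA_n$, choose an edge leading from $\cA_n$ to a site $x\notin\cA_n$ with probability proportional to $G_{\cA_n}(x)^\eta$, and set $\cA_{n+1}=\cA_n\cup\{x\}$.
This is the \emph{dielectric breakdown model}.
The case $\eta=0$ is the Eden model and $\eta=1$ is diffusion limited aggregation (DLA).
When $\eta<0$, the sites in a hole have infinite weight, so they are added first, in any order.

We assume throughout that $-1<\eta<0$ and set
$$
\gamma=-\eta,\qquad \beta=\frac1{1-\gamma}.
$$
It is convenient to work in continuous time and to fill holes instantly.
Write $\deg_A(x)$ for the number of neighbours of $x$ in $A$.
Let $(A_t:t\ge0)$ be the Markov chain, starting from $\{0\}$, which jumps from $A$ to the zero set of $G_{A\cup\{x\}}$ at rate
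\begin{equation}\label{RATE}
\deg_A(x)\,G_A(x)^{-\gamma},\qquad x\notin A.
\end{equation}
These rates depend on the whole cluster. They are unbounded, being very large in narrow channels.
We shall see that the chain does not explode.

One step of our proof resembles the method by which Norris and Turner \cite{NT} showed that small-particle HL$(0)$ clusters are discs.
They fix a point outside the cluster and follow its image under the inverse conformal maps.
The potential at that point falls, on average, by the same amount $c$ with each arrival.
An exponential martingale estimate then determines when the point is reached, with enough precision to treat all points at once.
For the dielectric breakdown model the potential does not have constant drift.
However, in HL$(0)$, the potential divided by $c$ is essentially the expected time left before the point is reached, and this quantity has constant drift in any model.
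We use it in place of the potential.
There is no formula for it, but its jumps can be bounded, because the rates \eqref{RATE} increase with $A$.

The results are stated in Section \ref{RES}, and some potential theory is collected in Section \ref{EST}.
The martingale argument is carried out in Section \ref{FLA}, for a front which is initially flat.
In Section \ref{SPD} we deduce that such a front has an asymptotic speed in each direction.
Section \ref{IO} compares the cluster with flat fronts, from the outside and from the inside.
The two comparisons are matched in Section \ref{LS}, using the convex hull of the limit points of the cluster.

\section{Review of related work}
For the Eden model, a limit shape has been known since Richardson \cite{Rich}.
The proof uses the subadditivity of first passage times.
Whether that shape has a differentiable boundary is a long-standing question; see \cite{ADH}.
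For $\eta\ne0$ there is no first passage representation, and to our knowledge no limit shape has been obtained for any such $\eta$.
Rigorous work has concentrated on positive $\eta$, where clusters are expected to be fractal.
Kesten \cite{K87} bounded the growth rate of DLA.
Losev and Smirnov \cite{LS} extended this bound to a range of positive $\eta$, and name the description of scaling limits as an outstanding problem for the family.

Hastings and Levitov \cite{HL} proposed planar models HL$(\alpha)$ built from iterated conformal maps.
On the large scale, the boundary should move with normal velocity proportional to $|\nabla G|^{\alpha-1}$, so $\alpha$ corresponds to $\eta+1$.
They predicted a stable phase for $\alpha<1$, in which the limit shape is deterministic.
The case $\alpha=0$, which has no feedback, was settled in \cite{NT}.
For $0<\alpha<1$, the published limit theorems require the feedback to be smoothed over a length $\sigma$ much larger than the particle size $\delta$.
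Johansson Viklund, Sola and Turner \cite{JST} assume $\sigma\gg(\log(1/\delta))^{-1/2}$.
Norris, Silvestri and Turner \cite{NST} reach $\sigma\ge\delta^{1-\ve}$, for a class which includes continuum dielectric breakdown models.
In these regimes the local growth rate is asymptotically deterministic.
The regime $\sigma\asymp\delta$, where it is not, is identified in \cite{JST} as the natural one, and the existence of limit clusters there is left open.

The present paper proves the existence of the stable phase for the lattice model, in the whole range corresponding to $0<\alpha<1$, with feedback acting on the scale of one particle.

We draw on several earlier ideas.
The observation that monotonicity bounds the jumps of an expected hitting time is due to Aldous \cite{Ald}.
Martingale concentration for passage times goes back to Kesten \cite{K93}.
Concentration has been used to define the speed of a flat front by Gravner and Griffeath \cite{GG}, for local growth rules, and by Armstrong and Cardaliaguet \cite{AC}, for geometric motions.
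Our use of convex level sets follows the theory of Bernoulli free boundary problems, as in Henrot and Shahgholian \cite{HS}.

\section{Statement of results}\label{RES}
By a \emph{convex body} we mean a compact convex subset of $\R^d$ having $0$ as an interior point.

\begin{theorem}\label{SHAPE}
Let $d\ge2$ and $-1<\eta<0$.
There is a deterministic convex body $\hat K$, of unit volume, such that almost surely, for all $\ve>0$ and all sufficiently large $n$,
$$
\big((1-\ve)n^{1/d}\hat K\big)\cap\Z^d\sse\cA_n\sse(1+\ve)n^{1/d}\hat K.
$$
The boundary of $\hat K$ is continuously differentiable.
\end{theorem}

This will follow from a more precise statement in continuous time.
For a convex body $K$, let $g_K$ be the continuous function on $\R^d$ which vanishes on $K$, is harmonic off $K$, and behaves as in \eqref{NORM}.
For a unit vector $\nu$ and $\ell\in(0,1)$, set
$$
h_K(\nu)=\max_{x\in K}x\cdot\nu,\qquad K_\ell=\{g_K\le\ell\},\qquad
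D_K(\nu,\ell)=\frac{h_{K_\ell}(\nu)-h_K(\nu)}{\ell}.
$$
In Section \ref{SPD} we construct a function $\kappa$ on the unit sphere, which is bounded and bounded away from $0$.
The number $\kappa(\nu)$ is the time taken by a flat front with normal $\nu$ to advance unit distance in a potential of unit slope.
Call $K$ \emph{admissible} if
\begin{equation}\label{ADM}
\beta\,\kappa(\nu)\,h_K(\nu)\le D_K(\nu,\ell)^\gamma\qquad\text{for all $\nu$ and all $\ell\in(0,1)$}.
\end{equation}
Informally, $D_K$ is the reciprocal of the slope of $g_K$, and \eqref{ADM} says that the boundary of $t^\beta K$ moves no faster than the normal velocity $|\nabla G|^\eta/\kappa(\nu)$.

\begin{theorem}\label{MAIN}
There is an admissible convex body $K$ which contains every other.
Almost surely, for all $\ve>0$ and all sufficiently large $t$,
$$
\big((1-\ve)t^\beta K\big)\cap\Z^d\sse A_t\sse(1+\ve)t^\beta K.
$$
\end{theorem}

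\begin{theorem}\label{SMOOTH}
The body $K$ has a unique supporting hyperplane at each boundary point.
\end{theorem}

The proofs apply also to the site version of the model, in which $\deg_A(x)$ is replaced by $\deg_A(x)\wedge1$.
We do not compute $\kappa$, and we do not claim that $K$ is a ball.
We do not treat $\eta\le-1$.
The monotonicity on which we rely fails for $\eta>0$, and it fails for the conformal models HL$(\alpha)$, so our results do not apply to them.

\section{Some basic estimates}\label{EST}
We write $c$ and $C$ for positive finite constants, which may change from line to line.
They may depend on $d$, on $\gamma$, and on quantities declared to be fixed.
For $Q\sse\Z^d$, write $\pd Q$ for the set of sites outside $Q$ having a neighbour in $Q$.
For each unit vector $\nu$, choose a lattice unit vector $e=e(\nu)$ with $e\cdot\nu\ge d^{-1/2}$, and use the coordinates
$$
y(x)=x\cdot\nu,\qquad s(x)=x-y(x)\nu.
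$$

The function $G_A$ is subharmonic on all of $\Z^d$.
By the maximum principle, $A\sse B$ implies $G_B\le G_A$.
So each site $x\notin B$ is added to $B$ at least as fast as it is added to $A$.
The filling of holes also preserves inclusion.
Hence two chains started from $A\sse B$ can be coupled so that they remain ordered: whenever a site outside the larger set is added to the smaller one, we add it to both.
We refer to this construction as the \emph{basic coupling}, and use it also for other pairs of chains whose rates are ordered.

We need one classical fact from convex potential theory.
\emph{If $K$ is a convex body, then $K_\ell$ is convex for all $\ell\in(0,1)$, and $\nabla g_K\ne0$ outside $K$.}
See \cite[Section 2.2]{Pom} for $d=2$ and \cite{Gab,Lew,CS} for $d\ge3$.
Call $L$ \emph{regular} if $L=K_\ell$ for some convex body $K$ and some $\ell\in(0,1)$.
Then $\pd L$ is smooth and
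$$
g_L=c_\ell(g_K-\ell)^+,
$$
where $c_\ell=1$ if $d=2$ and $c_\ell=1/(1-\ell)$ if $d\ge3$.
Thus $g_L$ continues harmonically from the outside across $\pd L$, and $\nabla g_L$ on $\pd L$ refers to this continuation.
Balls centred at $0$ are regular, as are dilates of regular bodies.
Write $G_{RL}$ for the potential of $(RL)\cap\Z^d$.

\begin{lemma}\label{APPROX}
Fix a regular body $L$. For all large $R$ and all $x\in\Z^d$,
$$
|G_{RL}(x)-g_L(x/R)|\le C/R.
$$
\end{lemma}
\begin{proof}
Write $L=K_\ell$ and set $f(x)=c_\ell(g_K(x/R)-\ell)$ and $w(x)=R^{d-2}|x|^{1-d}$.
Outside $K_{\ell/2}$, the fourth derivatives of $g_K$ are $O(|x|^{-d-2})$.
So, for $x\notin RL$, the discrete Laplacian satisfies
$$
|\Delta f(x)|\le CR^{d-2}|x|^{-d-2},\qquad \Delta w(x)\ge cR^{d-2}|x|^{-d-1}.
$$
Hence both functions $\pm(G_{RL}-f)+w$ are subharmonic outside $RL$ when $R$ is large.
They are bounded, and they tend to $0$ at infinity if $d\ge3$.
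They are at most $C/R$ at those sites of $RL$ which have a neighbour outside $RL$.
The claim follows by the maximum principle.
\end{proof}

\begin{lemma}\label{SLAB}
Let $K$ be a convex body and let $w\in\pd K_\ell$ have outward normal $\nu$. Then
$$
|\nabla g_K(w)|\le1/D_K(\nu,\ell).
$$
\end{lemma}
\begin{proof}
On the slab $\{h_K(\nu)<x\cdot\nu<h_{K_\ell}(\nu)\}$, the function $g_K$ is harmonic and non-negative, and it is at least $\ell$ on the upper face.
So $g_K(x)\ge(x\cdot\nu-h_K(\nu))/D_K(\nu,\ell)$ there.
Since $K_\ell$ is convex, $w$ lies on the upper face, and equality holds at $w$.
Differentiate at $w$ in the direction $-\nu$.
\end{proof}

The next lemma supplies a barrier for a region slightly smaller than a half-space.

\begin{lemma}\label{BARR}
There is an integer $j_0=j_0(d)$ with the following property.
For each $\nu$, there is a function $\psi$ on $\{x\in\Z^d:y\ge-1\}$ which is discrete subharmonic on $\{y\ge0\}$ and satisfies $\psi\le y-\sqrt{|s|}$ and $\psi(j_0e)\ge1$.
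\end{lemma}
\begin{proof}
Set $f=\sqrt w$, where $w(x)=|x|+2d\,y(x)$.
On $\{y>0\}\sse\R^d$ we have $f\ge\sqrt{|s|}$ and
$$
|\nabla w|^2\ge1+4d^2,\qquad w\nabla^2w=\frac{(d-1)w}{|x|}\le(d-1)(1+2d),
$$
where $\nabla^2$ is the continuum Laplacian. So
$$
\nabla^2f=\tfrac14w^{-3/2}\big(2w\nabla^2w-|\nabla w|^2\big)\le-\tfrac14(2d+3)w^{-3/2}.
$$
The fourth derivatives of $f$ are $O(|x|^{-7/2})$ on this half-space.
Hence $\psi(x)=y(x)-f(x+b\nu)$ is discrete subharmonic on $\{y\ge0\}$ for some $b=b(d)\ge2$.
Finally, $\psi(je)\ge jd^{-1/2}-\sqrt{(2d+1)(j+b)}$, which exceeds $1$ for large $j$.
\end{proof}

\section{Fluid limit analysis for a flat front}\label{FLA}
Fix a unit vector $\nu$ and a large real number $r$. Define subsets of $\Z^d$ by
\begin{align*}
H&=\{y\le0\},& Q&=\{0<y<r^2,\ |s|<r^5\},\\
Q^*&=Q\cap\{y\le2r\},& Z&=Q\cap\{r<y\le r+1\}.
\end{align*}
For $H\sse B\sse H\cup Q$, let $u_B$ be the function which vanishes on $B$, equals $y^+$ off $Q$, and is harmonic on $Q\sm B$.
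It is non-negative, is subharmonic on $H\cup Q$, and is non-increasing in $B$.
The zero set of $u_H$ is $H$.
The \emph{flat process} $(B_t:t\ge0)$ with parameters $(\nu,r)$ starts from $H$, and jumps from $B$ to the zero set $B^x$ of $u_{B\cup\{x\}}$ at rate
$$
q(B,x)=\deg_B(x)\,u_B(x)^{-\gamma},\qquad x\in Q^*\sm B.
$$
This is a finite Markov chain, to which the basic coupling applies.
By the maximum principle, $u_B\le y+1$ on $Q\cup\pd Q$. So
\begin{equation}\label{MINRATE}
\text{every non-zero rate is at least $1/b$, where $b=(2r+1)^\gamma$.}
\end{equation}

Set $T_z=\inf\{t\ge0:z\in B_t\}$.
If $z$ can be reached from $H$ then, by monotonicity, it can be reached from every state.
So either $\E(T_z)<\infty$ or $T_z=\infty$ almost surely.
The first alternative holds for some $z\in Z$, since the sites $e,2e,\dots$ can be added in turn.
Set $\theta=(1-\gamma)/4$ and define
$$
\kappa(\nu,r)=\frac1r\min_{z\in Z}\E(T_z),\qquad
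\kappa^\pm(\nu,r)=\frac{\kappa(\nu,r)\pm r^{-\theta}}{1\mp r^{-\theta}}.
$$
Let $z_*\in Z$ be a site at which the minimum is attained.

The following is analogous to the fluid limit estimate in \cite{NT}.
The bound on the jumps is obtained as in \cite{Ald}.
From now on, `large $r$' means larger than a constant which does not depend on $\nu$.

\begin{proposition}\label{CONC}
For all large $r$ and all $z\in Z$,
$$
\PP\big(T_{z_*}\ge r\kappa^+(\nu,r)\big)\le e^{-r^\theta},\qquad
\PP\big(T_z\le r\kappa^-(\nu,r)\big)\le e^{-r^\theta}.
$$
\end{proposition}
\begin{proof}
We may assume that $T=T_z$ has finite mean.
Write $m(B)$ for the mean of $T$ starting from the state $B$, and set $\delta_x=m(B)-m(B^x)$.
By the basic coupling, $\delta_x\ge0$.
On conditioning on the first jump we obtain, when $z\notin B$,
$$
\sum_xq(B,x)\delta_x=1.
$$
All terms are non-negative, so \eqref{MINRATE} forces $\delta_x\le b$ whenever $q(B,x)>0$.
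For $|\lambda|\le1/b$, we therefore have
$$
\sum_xq(B,x)(e^{-\lambda\delta_x}-1)\le\sum_xq(B,x)(-\lambda\delta_x+\lambda^2\delta_x^2)\le-\lambda+\lambda^2b.
$$
Hence $\exp\{\lambda m(B_{t\wedge T})+(\lambda-\lambda^2b)(t\wedge T)\}$ is a supermartingale, and
$$
\E\big(e^{(\lambda-\lambda^2b)T}\big)\le e^{\lambda\E(T)}.
$$
Take $\lambda=\pm r^{-\theta}/b$. By Markov's inequality, each of the events
$$
\{(1-r^{-\theta})T\ge\E(T)+br^{2\theta}\},\qquad\{(1+r^{-\theta})T\le\E(T)-br^{2\theta}\}
$$
has probability at most $e^{-r^\theta}$.
Since $\gamma=1-4\theta$, we have $br^{2\theta}\le r^{1-\theta}$ for large $r$.
It remains to note that $\E(T_z)\ge r\kappa(\nu,r)$, with equality for $z=z_*$.
\end{proof}

Since the rates have no upper bound, the usual counting of paths does not show that the front has finite speed.
We bound instead an envelope of the front, which can be raised only at sites where the rate is moderate.

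\begin{proposition}\label{FINITE}
There is a constant $c>0$ such that $\kappa(\nu,r)\ge c$ for all $\nu$ and all large $r$.
\end{proposition}
\begin{proof}
For $k$ in the hyperplane $\nu^\perp$ and for $H\sse B\sse H\cup Q$, set
$$
\phi(k)=\sqrt{|k|/d},\qquad F_B(k)=\sup_{x\in B}\big(y(x)-\phi(s(x)-k)\big).
$$
Since $\phi$ is subadditive, $|F_B(k)-F_B(k')|\le\phi(k-k')$.
Call $x\in Q$ \emph{exposed} if $y(x)>F_B(s(x))$.
Adding sites which are not exposed leaves $F_B$ unchanged.

We claim that $u_B(x)\ge c$ if $x$ is exposed.
Set $V=\{v\in\Z^d:y(v)\ge\phi(s(v))\}$. Then $x+V$ does not meet $B$.
Take $\psi$ as in Lemma \ref{BARR}, and compare $u_B$ with $\psi(\cdot-x)$ on $(x+V)\cap Q$.
At a boundary site outside $x+V$ we have $\psi(\cdot-x)\le0$.
At a boundary site in $x+V$, which is then outside $Q$, we have $u_B=y\ge\psi(\cdot-x)$.
So $u_B\ge\psi(\cdot-x)$ on $(x+V)\cap Q$.
The path $x,x+e,\dots,x+j_0e$ lies in $x+V$.
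Either it leaves $Q$, at a site where $u_B\ge d^{-1/2}$, or it ends at a site where $u_B\ge1$.
By the mean value property along the path, $u_B(x)\ge(2d)^{-j_0}d^{-1/2}$, as claimed.

It follows that the filling of holes does not change $F_B$, and that exposed sites are added at rate at most $C$.
Set
$$
\Sigma(B)=\int_{|k|\le r^5+1}e^{F_B(k)}\,dk.
$$
An exposed site $x$ adjacent to $B$ satisfies $F_B(s(x))<y(x)\le F_B(s(x))+2$.
So at most $C$ such sites project to any unit ball of $\nu^\perp$.
Adding $x$ increases $\Sigma$ by at most
$$
\int_{\nu^\perp}e^{y(x)-\phi(s(x)-k)}\,dk\le C\int_{|k-s(x)|\le1}e^{F_B(k)}\,dk.
$$
On summing over $x$, we see that $\Sigma$ has drift at most $C\Sigma$.
Since $F_H\le0$, this gives $\E(\Sigma(B_t))\le Cr^{5(d-1)}e^{Ct}$.
If $B_t$ meets $Z$ then $\Sigma(B_t)\ge ce^r$.
Hence, for a sufficiently small $c>0$ and all large $r$, we have $\PP(T_{z_*}\le cr)\le1/2$, and the result follows.
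\end{proof}

\section{The speed of a flat front}\label{SPD}
The site $z_*$ need not be near the centre of $Z$, and we know nothing about the other sites of $Z$ from above.
This does not matter, because we can translate the flat process so as to place $z_*$ wherever we wish.

\begin{lemma}\label{STEP}
Let $z\in\Z^d$, let $g>0$, and let $r$ be large.
Start the chain $(A_t)$ from a state whose potential $v$ satisfies
\begin{equation}\label{SLOPE}
v(x)\le g\,\big((x-z)\cdot\nu+r\big)^+\qquad\text{whenever }|x-z|\le3r^5.
\end{equation}
Then $z$ belongs to the cluster at time $g^\gamma r\kappa^+(\nu,r)$ with probability at least $1-e^{-r^\theta}$.
The same holds for a flat process with any parameters $(\nu',r')$, provided that all sites with $|x-z|\le3r^5$ lie in the set $H\cup Q^*$ of that process.
\end{lemma}
\begin{proof}
Translate by a lattice vector so that $z=z_*$.
Since $y(z_*)>r$, condition \eqref{SLOPE} gives $v\le gy^+$ on $\pd Q$.
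This inequality persists, because the potential decreases with time.
In particular, the cluster contains $H\cap\pd Q$.

Suppose that $B$ is a state of the $(\nu,r)$ flat process and that the cluster contains $B\cap Q$.
Its potential $v$ is subharmonic on $Q$, so $v\le gu_B$ on $Q$.
Each site $x\in Q^*$ outside the cluster has at least $\deg_B(x)$ neighbours in it, and is therefore added at rate at least $g^{-\gamma}q(B,x)$.
Once $x$ is in the cluster, we have $v\le gu_{B\cup\{x\}}$ on $Q$, so the cluster contains $B^x\cap Q$.
Hence, under the basic coupling, the cluster at time $g^\gamma t$ contains $B_t\cap Q$ for all $t$.
Now apply Proposition \ref{CONC}.
\end{proof}

The next estimate takes the place of subadditivity.

\begin{proposition}\label{SUB}
There is a constant $C<\infty$ such that, for all large $r$, all $r'\in[r^6,r^{36}]$ and all $\nu,\nu'$ with $|\nu-\nu'|\le r^{-5}$,
$$
1+\kappa(\nu',r')\le(1+Cr^{-\theta})\big(1+\kappa(\nu,r)\big).
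$$
\end{proposition}
\begin{proof}
Write $R=r'$. Consider the flat process with parameters $(\nu',R)$, and use the coordinates $y,s$ associated to $\nu'$. Set
$$
a_j=j(r-5),\qquad W_j=\tfrac12R^5-jR^3,\qquad S_j=\{x\in\Z^d:y\le a_j,\ |s|\le W_j\}.
$$
Let $J$ be the least integer with $a_J\ge R+1$. Then $Jr\le(1+C/r)R$.

Suppose that $j<J$ and that the current state $B$ contains $S_j$. This is true at time $0$ for $j=0$.
Take $x$ with $a_j<y(x)<R^2$ and $|s(x)|\le W_j-R^3/2$.
Run a simple random walk from $x$ until it leaves the set $\{a_j<y<R^2,\ |s|<W_j-1\}$.
On exit at the bottom we have $u_B=0$, and in any case $u_B\le R^2+2$.
By optional stopping, the probability of exit at the top is at most $(y(x)-a_j+1)/(R^2-a_j)$.
From any starting point, with probability at least $c$, the walk leaves the slab before moving a distance $R^2$ sideways.
So the probability of exit at the side is at most $Ce^{-cR}$.
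Since $u_B$ is subharmonic, we obtain
$$
u_B(x)\le g\,(y(x)-a_j+2),\qquad g=1+2/R.
$$
Now take $z\in S_{j+1}\sm S_j$ and $|x-z|\le3r^5$. Either $x\in S_j$, so $u_B(x)=0$, or the last estimate applies, and
$$
y(x)-a_j+2\le(x-z)\cdot\nu'+r-3\le(x-z)\cdot\nu+r.
$$
Thus \eqref{SLOPE} holds, and so does the proviso in Lemma \ref{STEP}.

The total number of such sites $z$, over all $j<J$, is bounded by a power of $r$.
By Lemma \ref{STEP} and the Markov property, the cluster contains $S_J$ at time $Jg^\gamma r\kappa^+(\nu,r)$ with probability at least $1/2$.
Now $S_J$ meets the layer $Z$ of the $(\nu',R)$ process.
So the second estimate of Proposition \ref{CONC} forces
$$
R\kappa^-(\nu',R)\le Jg^\gamma r\kappa^+(\nu,r),
$$
which implies the claim.
\end{proof}

\begin{corollary}\label{KAPPA}
The limit $\kappa(\nu)=\lim_{r\to\infty}\kappa(\nu,r)$ exists for all $\nu$, and $c\le\kappa(\nu)\le C$. Moreover,
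\begin{equation}\label{USC}
\limsup_{\nu'\to\nu,\ r'\to\infty}\kappa(\nu',r')\le\kappa(\nu).
\end{equation}
\end{corollary}
\begin{proof}
Fix $\nu$ and a large $r$.
Every $r'\ge r^6$ has the form $r_1^{6^k}$ with $r_1\in[r^6,r^{36}]$ and $k\ge0$.
Apply Proposition \ref{SUB} once to pass from $(\nu,r)$ to $(\nu',r_1)$, and then $k$ times in the fixed direction $\nu'$.
This gives
$$
1+\kappa(\nu',r')\le\big(1+\kappa(\nu,r)\big)\prod_{i\ge0}\big(1+Cr^{-6^i\theta}\big)
$$
whenever $|\nu'-\nu|\le r^{-5}$.
The product is finite and tends to $1$ as $r\to\infty$.
So the left side of \eqref{USC} is finite and is at most $\liminf_{r\to\infty}\kappa(\nu,r)$.
This proves both the existence of the limit and \eqref{USC}.
The upper bound follows by compactness of the sphere, and the lower bound from Proposition \ref{FINITE}.
\end{proof}

\section{Outer and inner bounds for the cluster}\label{IO}
We return to the chain $(A_t)$, which for the moment is defined up to its explosion time. Set
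$$
\sigma_\nu(a)=\inf\Big\{t\ge0:\max_{x\in A_t}x\cdot\nu>a\Big\}.
$$
Note that the holes of a set lie in its convex hull.

In the first comparison, the flat process is wider than the whole cluster, so no growth can enter it from the side.

\begin{proposition}\label{OUTER}
Fix a unit vector $\nu$, a regular body $L$, and constants $0<a_0<a_1<a_2$ and $\kappa'<\kappa(\nu)$.
Fix $\ell>0$ such that $g_L\ge\ell$ on $\{x\cdot\nu\ge a_2\}$.
Almost surely, for all sufficiently large integers $R$, if $\sigma_\nu(Ra_1)$ occurs before the cluster leaves $RL$, then
$$
\sigma_\nu(Ra_1)-\sigma_\nu(Ra_0)\ge\kappa'(a_1-a_0)\left(\frac\ell{a_2-a_0}\right)^\gamma R^{1-\gamma}.
$$
\end{proposition}
\begin{proof}
Set $r=R^{1/3}$ and take $a\in[Ra_0,Ra_1]$.
Choose a multiple $x_0$ of $e$ with $a+1\le x_0\cdot\nu\le a+2$.
We measure $y$ and $s$ from $x_0$, and translate the $(\nu,r)$ flat process by $x_0$.
At time $\sigma_\nu(a)$ the cluster lies in $H$.

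Consider a state $A\sse RL\cap\{y\le r\}$.
By Lemma \ref{APPROX}, we have $G_A\ge G_{RL}\ge\ell-C/R$ on $\{x\cdot\nu\ge Ra_2\}$.
Also $G_A$ is non-negative, and is harmonic on $\{y>r\}$.
On comparing with a linear function, we obtain
$$
G_A\ge g_1(y-r)\quad\text{on }\{y>r,\ x\cdot\nu<Ra_2\},\qquad g_1=\frac{\ell-C/R}{R(a_2-a_0)+1}.
$$
Set $g=(1-1/r)g_1$. We claim that $G_A\ge gy^+$ on $\pd Q$ for large $R$.
At the top, where $r^2\le y\le r^2+1$, this follows from the last estimate, since $r^2=o(R)$.
At the side we have $|x|\ge R^{5/3}/2$, so $G_A\ge G_{RL}\ge1/2\ge gy^+$.
At the bottom there is nothing to prove.

Hence, if $B$ is a state of the flat process and $A\sse B$, then $G_A\ge gu_B$ on $Q$.
A site $x\notin B$ adjacent to $A$ lies in $Q^*$, and is added to $A$ at rate at most $g^{-\gamma}q(B,x)$.
Any hole so created lies in $H\cup Q$, where $u_{B\cup\{x\}}$ is subharmonic, so it is contained in $B^x$.
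We can therefore couple the two chains so that
$$
A_{\sigma_\nu(a)+g^\gamma t}\sse B_t
$$
up to and including the time at which the cluster leaves $RL\cap\{y\le r\}$.
If the cluster passes height $r$ while still inside $RL$, then it contains a site of $Z$ at that time.
By Proposition \ref{CONC}, off an event of probability at most $Cr^{5(d-1)}e^{-r^\theta}$, we thus have
$$
\sigma_\nu(a+r+2)-\sigma_\nu(a)\ge g^\gamma r\kappa^-(\nu,r),
$$
provided that $\sigma_\nu(a+r+2)$ occurs before the cluster leaves $RL$.

Add these estimates over $\lfloor R(a_1-a_0)/(r+2)\rfloor$ consecutive intervals.
We have $\kappa^-(\nu,r)\to\kappa(\nu)$ and $Rg\to\ell/(a_2-a_0)$ as $R\to\infty$.
The result follows by the Borel--Cantelli lemma.
\end{proof}

\begin{corollary}\label{UPPER}
Almost surely, the chain does not explode, and $\max_{x\in A_t}|x|\le Ct^\beta$ for all sufficiently large $t$.
\end{corollary}
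\begin{proof}
Apply Proposition \ref{OUTER} in each of the $2d$ lattice directions, taking for $L$ the ball of radius $3\sqrt d$, with $a_0=1$, $a_1=2$ and $a_2=6\sqrt d$.
When the cluster first leaves $[-2R,2R]^d$, it is still inside $RL$.
So this time is at least $cR^{1-\gamma}$ for all sufficiently large $R$.
\end{proof}

The rate at which a given boundary site is added is positive and does not decrease.
So every site eventually joins the cluster.

In the second comparison, the flat process is so small that the boundary of the cluster can be treated as a hyperplane.

\begin{proposition}\label{INNER}
Fix a regular body $L$ and write $\nu_w$ for the outward normal at $w\in\pd L$. Suppose that
\begin{equation}\label{SUBSOL}
\beta\,\kappa(\nu_w)\,(w\cdot\nu_w)\,|\nabla g_L(w)|^\gamma<1\qquad\text{for all }w\in\pd L.
\end{equation}
Then, almost surely, $(t^\beta L)\cap\Z^d\sse A_t$ for all sufficiently large $t$.
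\end{proposition}
\begin{proof}
By \eqref{USC} and compactness, there is an $\ve>0$ such that, for all sufficiently large $r$ and all $w\in\pd L$,
\begin{equation}\label{MARGIN}
\beta\,\kappa^+(\nu_w,r)\,(w\cdot\nu_w)\,|\nabla g_L(w)|^\gamma\le1-4\ve.
\end{equation}
Take $R$ large and set $\rho=R^{1/20}$.
Suppose that the cluster $A$ contains $(RL)\cap\Z^d$, and let $z$ be a site in $(R+\rho)L\sm RL$.
Write $Rw$ for the point of $RL$ nearest to $z$, and set $\nu=\nu_w$ and $p=|\nabla g_L(w)|$.
Then
$$
|z-Rw|=(z-Rw)\cdot\nu\le\rho\,(w\cdot\nu).
$$
Both $p$ and $w\cdot\nu$ are bounded and bounded away from $0$.
By Lemma \ref{APPROX} and Taylor's theorem, there is a constant $C_0$ such that, for $x\notin RL$ with $|x-Rw|\le R^{1/3}$,
$$
G_A(x)\le G_{RL}(x)\le\frac pR\big((x-Rw)\cdot\nu+C_0\big).
$$
For $x\in RL$ we have $G_A(x)=0$.
Set $r=\rho\,(w\cdot\nu)+C_0$, so that $r^5\le CR^{1/4}$.
Then \eqref{SLOPE} holds with $g=p/R$.
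By \eqref{MARGIN}, for large $R$,
$$
g^\gamma r\kappa^+(\nu,r)\le(1-3\ve)\frac{\rho R^{-\gamma}}\beta\le(1-2\ve)\big((R+\rho)^{1-\gamma}-R^{1-\gamma}\big).
$$
By Lemma \ref{STEP}, all such sites $z$ have joined the cluster by this time, except with probability at most $CR^d\exp(-cR^{\theta/20})$.

Define $R_0=1$ and $R_{j+1}=R_j+R_j^{1/20}$, and let $t_j$ be the first time at which the cluster contains $(R_jL)\cap\Z^d$.
These times are finite.
By the strong Markov property and the Borel--Cantelli lemma, almost surely, for all large $j$,
$$
t_{j+1}-t_j\le(1-2\ve)\big(R_{j+1}^{1-\gamma}-R_j^{1-\gamma}\big).
$$
Hence $t_j\le(1-\ve)R_j^{1/\beta}$ for all large $j$. Since $R_{j+1}/R_j\to1$, the result follows.
\end{proof}

\section{The limit shape}\label{LS}
\begin{lemma}\label{HULL}
There is a deterministic convex body $K$ such that, almost surely, for all $\nu$,
$$
\limsup_{t\to\infty}\,t^{-\beta}\max_{x\in A_t}x\cdot\nu=h_K(\nu).
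$$
Almost surely, for all $\ve>0$, we have $A_t\sse(1+\ve)t^\beta K$ for all sufficiently large $t$.
\end{lemma}
\begin{proof}
Denote the left side by $h(\nu)$.
Fix $\nu$ and $a\in\R$, and write $p(A)$ for the probability that $h(\nu)>a$ when the chain starts from $A$.
This event is invariant under time shifts, so $(p(A_t):t\ge0)$ is a martingale which converges to its indicator.
By the basic coupling, $p$ is non-decreasing in $A$.
So the martingale is non-decreasing, and hence constant.
Therefore the event has probability $0$ or $1$, and $h(\nu)$ is almost surely constant.

By Corollary \ref{UPPER}, the functions $\nu\mapsto t^{-\beta}\max_{x\in A_t}x\cdot\nu$ are bounded and uniformly Lipschitz for large $t$.
So $h$ is almost surely equal to a deterministic function.
Being an upper limit of support functions, it is the support function of a compact convex set $K$.
For a ball of radius $\lambda$, the left side of \eqref{SUBSOL} is at most $C\lambda^{1-\gamma}$.
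So, by Proposition \ref{INNER}, $K$ contains a small ball about $0$.
The final claim follows on considering a sufficiently fine finite set of directions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Take $K$ as in Lemma \ref{HULL}. We show first that $K$ is admissible.
Fix $\nu$ and $0<\ell'<\ell<1$ and $\kappa'<\kappa(\nu)$, and write $h=h_K(\nu)$. For small $\ve>0$, set
$$
a_0=(1-\ve)^\beta(h+\ve^2),\qquad a_1=h-2\ve^2,\qquad a_2=h_{K_\ell}(\nu),\qquad L=K_{\ell'}.
$$
Then $a_1-a_0=\beta h\ve+O(\ve^2)$, and $g_L\ge\ell-\ell'$ on $\{x\cdot\nu\ge a_2\}$.
Almost surely, there are arbitrarily large times $t$ at which $\max_{x\in A_t}x\cdot\nu\ge(h-\ve^2)t^\beta$.
For such $t$, set $R=\lceil t^\beta\rceil$. If $t$ is large enough then, by Lemma \ref{HULL},
$$
\sigma_\nu(Ra_1)\le t,\qquad\sigma_\nu(Ra_0)\ge(1-\ve)t,\qquad A_t\sse RL.
$$
Since $R^{1-\gamma}\ge t$, Proposition \ref{OUTER} gives
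$$
\ve\ge\kappa'(a_1-a_0)\left(\frac{\ell-\ell'}{a_2-a_0}\right)^\gamma.
$$
Divide by $\ve$, and let $\ve\to0$, then $\ell'\to0$ and $\kappa'\to\kappa(\nu)$, to obtain \eqref{ADM}.

Now let $M$ be any admissible convex body and fix $\lambda\in(0,1)$.
Take $\ell\in(0,1)$ and set $L=\lambda M_\ell$.
Let $w\in\pd M_\ell$ have outward normal $\nu$.
Then $|\nabla g_L(\lambda w)|=c_\ell|\nabla g_M(w)|/\lambda$.
By Lemma \ref{SLAB} and \eqref{ADM},
$$
\beta\,\kappa(\nu)\,(\lambda w\cdot\nu)\,|\nabla g_L(\lambda w)|^\gamma
\le\lambda^{1-\gamma}c_\ell^\gamma\,\frac{\beta\,\kappa(\nu)\,h_{M_\ell}(\nu)}{D_M(\nu,\ell)^\gamma}
\le\lambda^{1-\gamma}c_\ell^\gamma\,\frac{h_{M_\ell}(\nu)}{h_M(\nu)}.
$$
As $\ell\to0$, the right side tends to $\lambda^{1-\gamma}<1$, uniformly in $\nu$.
So \eqref{SUBSOL} holds for small $\ell$.
By Proposition \ref{INNER}, almost surely, $(\lambda t^\beta M)\cap\Z^d\sse A_t$ for all sufficiently large $t$.

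Since $\lambda$ was arbitrary, we deduce that $M\sse K$.
On taking $M=K$, we obtain the inner inclusion in the theorem.
The outer inclusion was shown in Lemma \ref{HULL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SMOOTH}]
Both $\kappa$ and $h_K$ are bounded away from $0$.
So, by \eqref{ADM} and Lemma \ref{SLAB}, we have $|\nabla g_K|\le C$ on $\{0<g_K<1\}$.
Hence $g_K(x)\le C\operatorname{dist}(x,K)$ near $K$.

Suppose that $K$ has two supporting hyperplanes at a point $z$.
Then the complement of $K$ contains an open wedge, of some angle $\omega>\pi$, whose edge passes through $z$.
In polar coordinates $(\rho,\vartheta)$ about the edge, the function $\rho^{\pi/\omega}\sin(\pi\vartheta/\omega)$ is positive and harmonic in the wedge, and vanishes on its boundary.
Let $f$ be the harmonic function, on the part of the wedge within distance $2$ of $z$, which vanishes on the faces of the wedge and agrees with $g_K$ on the sphere.
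Then $0<f\le g_K$.
By the boundary Harnack principle, $f\ge c\rho^{\pi/\omega}$ at small distance $\rho$ from $z$ along the bisector.
Since $\pi/\omega<1$, this contradicts the linear upper bound for $g_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SHAPE}]
For each $n\ge2$, there is a jump time $t=t(n)$ such that $A_{t-}\sse\cA_n\sse A_t$, and $t(n)\to\infty$ by Corollary \ref{UPPER}.
By Theorem \ref{MAIN}, almost surely, for all $\ve>0$ and all large $n$,
$$
\big((1-\ve)t^\beta K\big)\cap\Z^d\sse\cA_n\sse(1+\ve)t^\beta K.
$$
On counting sites, we find that $n/t^{\beta d}\to\operatorname{vol}(K)$.
So the required inclusions hold with $\hat K=\operatorname{vol}(K)^{-1/d}K$.
A convex body with a unique supporting hyperplane at each boundary point has a continuously differentiable boundary, so Theorem \ref{SMOOTH} completes the proof.
\end{proof}

\end{document}
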